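\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{Rmk}[prop]{Remark}
\def\R{\mathbb R}\def\T{\mathbb T}\def\P{\mathbb P}\def\E{\mathbb E}
\def\e{\varepsilon}\def\om{\omega}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cK{\mathcal K}\def\cD{\mathcal D}
\def\sA{\mathsf A}\def\sB{\mathsf B}\def\one{\mathbf 1}
\def\la{\langle}\def\ra{\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ker}{\operatorname{Ker}}

\begin{document}
\title[From colliding particles to Navier-Stokes]{From randomly colliding particles to Navier-Stokes at algebraic Knudsen numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ particles in the three-dimensional torus which move freely and collide elastically at random times. We prove that their density, momentum and energy follow the Navier-Stokes-Fourier equations when the Knudsen number is $N^{-\alpha}$, for any $0<\alpha<1/6$. Earlier derivations through kinetic theory allow at most a logarithmic number of collisions per particle. The fluid is non-ideal and has Enskog's transport coefficients. We obtain the compressible system with an error smaller than its viscous terms, and the incompressible system for as long as its solution is smooth. The data may be large and the velocities are not truncated.
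\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the passage from a system of colliding particles to the Navier-Stokes equations. Two routes have been followed since Hilbert raised the question, and each has met an obstacle.

The first route goes through a kinetic equation. For deterministic hard spheres, Bodineau, Gallagher and Saint-Raymond~\cite{BGS} reached the linear Stokes-Fourier system in this way. Deng, Hani and Ma~\cite{DHM} (see also~\cite{BGSS}) reached the incompressible Navier-Stokes-Fourier and compressible Euler equations of an ideal gas. In these works the number of collisions per particle is bounded by a power of an iterated logarithm of $N$. The same difficulty arises when collisions take place at random, as in the soft sphere gas of Cercignani~\cite{Cer} and the models of Rezakhanlou~\cite{Rez}. Lachowicz and Pulvirenti~\cite{LP} derived the Euler equations from such a gas, with a Knudsen number tending to zero slowly enough. The quantitative chaos estimates for these models, such as those of Graham and M\'el\'eard~\cite{GM}, grow exponentially with the number of collisions per particle, which must therefore be $O(\log N)$. The estimates of Mischler and Mouhot~\cite{MM} have no such growth, but they concern spatially homogeneous gases.

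The second route is direct. With the relative entropy method of Yau~\cite{Yau}, Olla, Varadhan and Yau~\cite{OVY} derived the Euler equations from a Hamiltonian system with noise. They had to modify the kinetic energy so that velocities are bounded, and viscosity is not visible at their precision. The incompressible Navier-Stokes equations were obtained by Esposito, Marra and Yau~\cite{EMY} and by Quastel and Yau~\cite{QY} from lattice gases with finitely many velocities; see~\cite{BL} for a version with a mesoscopic range. The viscous correction to a hyperbolic limit was justified by Landim, Olla and Yau~\cite{LOY} for the exclusion process, which has one conservation law.

To our knowledge it has remained open to derive the Navier-Stokes equations, compressible or incompressible, from a particle system in the continuum with the physical conservation laws and with a number of collisions per particle that is a power of $N$. We do this for a soft sphere gas. One step of our proof resembles the method by which Gallagher and Tristani~\cite{GT} showed that solutions of the Boltzmann equation live as long as the limiting Navier-Stokes flow. They regard the fluid solution as known and estimate only the difference. The singular linear term then has the size of a norm of the fluid solution, whatever the Knudsen number, and it is absorbed by an exponential weight built on that norm. A similar weight appears in our estimate for the law of the $N$ particles.

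\subsection{The models}
Fix a smooth radial function $\beta\ge0$ with compact support in $\{0<|y|<1\}\subset\R^3$ and $\int\beta=4\pi$. The parameters are the number of particles $N$, the Knudsen number $\e$ and a density parameter $d>0$. We set
$$
\ell:=d\e,\qquad n:=N\ell^3,\qquad \beta_\ell(y):=\ell^{-3}\beta(y/\ell).
$$
Let $\T^3=\R^3/\mathbb Z^3$. For $z=(x,v)$ and $z_*=(x_*,v_*)$ in $\T^3\times\R^3$ with $0<|x_*-x|<\ell$, we write
$$
\om:=\frac{x_*-x}{|x_*-x|},\qquad w:=(v-v_*)\cdot\om,\qquad v':=v-w\om,\qquad v_*':=v_*+w\om .
$$
The configuration $Z(t)=(z_1,\dots,z_N)(t)$ is the following Markov process. The particles move freely, $\dot x_i=v_i$. Each pair $\{z,z_*\}$ collides at rate
$$
\frac1{N\e}\,\beta_\ell(x_*-x)\,w_+ ,
$$
and its velocities then become $(v',v_*')$. Approaching particles thus bounce like hard spheres along their line of centers, and only the decision to collide is random. Mass, momentum and energy are conserved. In particular the rates are bounded along each trajectory and the process is global. A particle has about $n$ neighbors within distance $\ell$, and its mean free path is of order $\e$. Dynamics of this type were proposed by Donev, Alder and Garcia~\cite{DAG} to simulate non-ideal fluids.

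We turn to the fluid equations. Let $M(c):=(2\pi)^{-3/2}e^{-|c|^2/2}$, and let
$$
Lg(c):=\int_{\R^3\times\mathbb S^2}M(c_*)\,\big((c-c_*)\cdot\om\big)_+\,(g'+g'_*-g-g_*)\,d\om\, dc_*
$$
be the linearized hard sphere operator on $L^2(M)$. Its kernel is spanned by $1,c,|c|^2$, and $\Pi$ is the orthogonal projector onto it. Set $\sA:=c\otimes c-\frac13|c|^2I$ and $\sB:=\frac12(|c|^2-5)c$. Let $\widehat\sA,\widehat\sB\perp\Ker L$ solve $L\widehat\sA=-\sA$ and $L\widehat\sB=-\sB$, and put
$$
\eta_0:=\frac1{10}\int\sA:\widehat\sA\,M,\quad \kappa_0:=\frac13\int\sB\cdot\widehat\sB\,M,\quad d_j:=\frac{d^j}{4\pi}\int|y|^j\beta,\quad b:=\frac{2\pi}3d_1 .
$$
The Navier-Stokes-Fourier system for the density $\rho$, velocity $u$ and temperature $\theta$ is
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\partial_t\rho+\Div(\rho u)=0,\\
&\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla p=\e\Div\Sigma,\\
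&\partial_tE+\Div\big((E+p)u\big)=\e\Div(\Sigma u+\kappa\nabla\theta),
\end{aligned}\right.
\end{equation}
where $E:=\frac12\rho(|u|^2+3\theta)$, $\mathbb Du:=\nabla u+\nabla u^T-\frac23(\Div u)I$ and
\begin{equation}\label{coef}
\begin{gathered}
p:=\rho\theta(1+b\rho),\qquad \Sigma:=\eta\,\mathbb Du+\varpi(\Div u)I,\qquad \varpi:=\tfrac49\sqrt\pi\,d_2\,\rho^2\sqrt\theta,\\
\eta:=\eta_0\sqrt\theta\,\big(1+\tfrac25b\rho\big)^2+\tfrac35\varpi,\qquad
\kappa:=\kappa_0\sqrt\theta\,\big(1+\tfrac35b\rho\big)^2+\tfrac32\varpi .
\end{gathered}
\end{equation}
These are Enskog's formulas for a dense gas~\cite[Chapter 16]{CC}, with correlation factor one. With $(\rho,u,\theta)$ we associate $W:=(\rho,\rho u,E)$, the reduced velocity $c:=(v-u)/\sqrt\theta$, the local Maxwellian $\cM:=\rho\theta^{-3/2}M(c)$ and the corrector
\begin{equation}\label{g1}
g_1:=-\frac1{\rho\sqrt\theta}\Big[\big(1+\tfrac25b\rho\big)\widehat\sA(c):\nabla u+\big(1+\tfrac35b\rho\big)\widehat\sB(c)\cdot\frac{\nabla\theta}{\sqrt\theta}\Big].
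\end{equation}
The incompressible system, with $\eta$ and $\kappa$ evaluated at $\rho=\theta=1$, is
\begin{equation}\label{INSF}
\left\{\begin{aligned}
&\partial_t\bar u+\bar u\cdot\nabla\bar u+\nabla\bar p=\eta\Delta\bar u,\qquad \Div\bar u=0,\\
&c_p(\partial_t\bar\theta+\bar u\cdot\nabla\bar\theta)=\kappa\Delta\bar\theta,\qquad (1+2b)\bar\rho+(1+b)\bar\theta=0,
\end{aligned}\right.
\end{equation}
where $c_p:=\frac32+\frac{(1+b)^2}{1+2b}$.

\subsection{Notation}
We write $\la v\ra:=(1+|v|^2)^{1/2}$, $w_\pm:=\max(\pm w,0)$ and $D:=\partial_t+v\cdot\nabla_x$. The integral of $h$ against a measure $\zeta$ is $\la\zeta,h\ra$. The empirical measure and the empirical fields are
$$
\mu:=\frac1N\sum_i\delta_{z_i},\qquad W^N:=\frac1N\sum_i\phi(v_i)\,\delta_{x_i},\qquad \phi(v):=\big(1,v,\tfrac12|v|^2\big).
$$
Fourier transforms use the kernel $e^{-2\pi i\xi\cdot x}$. We measure fields in the norm
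$$
\|h\|_\ell^2:=\sum_{\xi\in\mathbb Z^3}\la\ell\xi\ra^{-6}|\widehat h(\xi)|^2 .
$$
It is an $L^2$ norm after averaging at scale $\ell$, and it dominates the $H^{-3}$ norm. Finally, viewing $\beta$ as a function of the radius, we define
$$
U(y):=\int_{|y|}^\infty\beta(r)\,dr\in C_c^\infty(\R^3),\qquad U_\ell(y):=d\,\ell^{-3}U(y/\ell),\qquad U_-:=\sup_{\R^3}\,(-\widehat U).
$$

\subsection{Main results}
A smooth triple $(\rho,u,\theta)$ on $[0,T]\times\T^3$ with $\int\rho\,dx=1$ is called a \emph{$K$-regular flow} if there is a positive $C^1$ function $a(t)$ such that
\begin{gather}
K^{-1}\le\rho,\theta\le K,\qquad |u|\le K,\qquad d\,U_-\,\rho\le1-K^{-1},\label{H1}\\
\max_{1\le j\le5}|\nabla_{t,x}^j(\rho,u,\theta)|\le a(t),\qquad a+|a'|\le K,\qquad\int_0^Ta(t)\,dt\le K,\label{H2}
\end{gather}
and if \eqref{NSF} holds up to an error bounded pointwise by $K\e^2a(t)$. The last condition in \eqref{H1} gives $1+\rho d\widehat U>0$, which is the usual stability condition against density waves. Since $dU_-\le d\int U=2b$, it holds for instance if $2b\rho\le1-K^{-1}$.

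\begin{thm}\label{main}
Let $K,m\ge2$ and $0<\delta\le1/4$. There are $C,\e_0>0$, depending only on $\beta,K,m,\delta$, with the following property. Assume that
\begin{equation}\label{regime}
\e\le\e_0,\qquad \e^{1/4}\le d\le K,\qquad \e^{-\delta}\ell^{-6}\le N\le\e^{-m},\qquad T\le\e^{-m}.
\end{equation}
Let $(\rho,u,\theta)$ be a $K$-regular flow on $[0,T]$. Let the particles be initially independent, with a common density $f_{\rm in}$ such that
\begin{equation}\label{data}
\iint\big|f_{\rm in}-\cM(1+\e g_1)\big|^2\cM^{-1}\,dx\,dv\le K\e^4\qquad\text{at }t=0 .
\end{equation}
Then with probability at least $1-\e^m$,
\begin{equation}\label{conv}
\sup_{t\le T}\|W^N(t)-W(t)\|_\ell\le C\big(\e^2+n^{-1/2}\big).
\end{equation}
Moreover, for each $t\le T$ the law of $z_1(t)$ is within $C(\e^2+n^{-1/2})$ of $\cM(1+\e g_1)$ in $L^1$.
\end{thm}

The right-hand side of \eqref{conv} is $O(\e^{3/2})$, so the viscous terms of \eqref{NSF} are resolved. Condition \eqref{data} is met, for a suitable $K$, by the normalized positive part of $\cM(1+\e g_1)$. The two classical regimes follow. To state them we abbreviate \eqref{NSF} as $\partial_tW+\Div\mathcal F(W)=\e\Div\mathcal V(W,\nabla W)$.

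\begin{thm}\label{limits}
Fix $d,\delta>0$ and $m\geq2$, and let $\e^{-6-\delta}\le N\le\e^{-m}$. The following estimates hold for small $\e$ with probability at least $1-\e^m$, and $C$ does not depend on $\e$ or $N$.

\smallskip\noindent$\bullet$ {\it The compressible case.} Let $W^0$ be a smooth solution of the Euler system $\partial_tW+\Div\mathcal F(W)=0$ on $[0,T]$, of mass one, with $\rho,\theta>0$ and $dU_-\rho<1$. Let $W^1$ be its Navier-Stokes correction:
$$
\partial_tW^1+\Div\big(\mathcal F'(W^0)W^1\big)=\Div\mathcal V(W^0,\nabla W^0),\qquad W^1(0)=0 .
$$
For independent initial data satisfying \eqref{data} with a fixed $K$,
$$
\sup_{t\le T}\|W^N-W^0-\e W^1\|_\ell\le C\big(\e^2+(N\e^3)^{-1/2}\big).
$$

\noindent$\bullet$ {\it The incompressible case.} Assume $dU_-<1$, and let $(\bar\rho,\bar u,\bar\theta)$ be a smooth mean free solution of \eqref{INSF} on $[0,T]$. Let the particles be initially independent, with the local Maxwellian law of parameters $(1+\e\bar\rho,\e\bar u,1+\e\bar\theta)|_{t=0}$. Then
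$$
\sup_{t\le T}\Big\|\frac{W^N(t/\e)-(1,0,\frac32)}\e-\big(\bar\rho,\bar u,\tfrac32(\bar\rho+\bar\theta)\big)(t)\Big\|_\ell\le C\big(\e+(N\e^5)^{-1/2}\big).
$$
If the solution is smooth on $\R^+$, one may take $T=\e^{-m}$.
\end{thm}

\begin{Rmk}
Theorem~\ref{limits} covers $\e=N^{-\alpha}$ for all $0<\alpha<1/6$. A particle then collides about $N^\alpha$ times per unit of fluid time in the first case, and $N^{2\alpha}$ times in the second. Theorem~\ref{main} also allows $d\to0$, where \eqref{coef} tends to the ideal gas law and to the coefficients of the hard sphere Boltzmann equation.
\end{Rmk}

\begin{Rmk}
The proof uses the randomness of the collisions and the mesoscopic range, since \eqref{regime} forces $n\ge N^{1/2}$. It says nothing about deterministic hard spheres. We do not claim that the exponent $1/6$ is optimal.
\end{Rmk}

The proof compares the law of the particles with an explicit function $G_t$ built from the flow. Up to a small linear term, the defect of $G_t$ in the forward equation is quadratic in the fluctuation of $\mu$. Its kernel has size $a(t)$ and not $1/\e$, because local Maxwellians nearly satisfy detailed balance. This term is not small, and we absorb it with a weight similar to that of~\cite{GT}. We stop the process when it leaves a tube whose width is proportional to $\exp(\lambda\int_0^ta)$. A maximum principle bounds the law of the stopped process by a multiple of $G_t$. For large $\lambda$ this multiple is too small to offset the cost of reaching the boundary of the tube. Inside the tube the gas is locally regular, so large velocities can be controlled by an inequality of Povzner type~\cite{Pov}.

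Some ingredients come from elsewhere. Corrected local equilibria are used as reference states in~\cite{EMY}. Quadratic defects estimated by large deviations appear in the entropy methods of~\cite{Yau,JW,JM}. The function $G_t$ is the modulated Gibbs weight of Bresch, Jabin and Wang~\cite{BJW}. The formal computation behind Section~\ref{sec:kin} is Enskog's.

\section{Main steps of the proof of Theorem~\ref{main}}
Below, $C$ and $\gamma$ denote large and small positive constants depending only on $\be\beta,K,m,\delta$. The symbol $o(1)$ refers to $\e\to0$, with the same uniformity. Replacing $a$ by $a+\e^m$ and $K$ by $K+1$, we may assume $a\ge\e^m$. We set
$$
R:=\ell^{-3}+N\e^4 .
$$
Thus $R/N=n^{-1}+\e^4$, and \eqref{regime} gives
\begin{equation}\label{R}
\gamma\e^{-3}\le R\le2\e^\delta n .
\end{equation}

\subsection{Main reductions}
Let $T_{ij}$ be the collision map of the pair $\{i,j\}$. It is an involution which preserves Lebesgue measure and changes $w$ into $-w$. The forward equation of the process is therefore $(\mathbf D+\Lambda)F=\cK F$, where $\mathbf D:=\partial_t+\sum_iv_i\cdot\nabla_{x_i}$ and
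$$
\Lambda:=\frac1{N\e}\sum_{i<j}(\beta_\ell w_+)(z_i,z_j),\qquad
\cK F:=\frac1{N\e}\sum_{i<j}(\beta_\ell w_-)(z_i,z_j)\,F\circ T_{ij}.
$$
The associated one-particle operator is an Enskog operator:
$$
J(f,h)(z):=\int\beta_\ell(x_*-x)\big[w_-f(x,v')h(x_*,v_*')-w_+f(x,v)h(x_*,v_*)\big]\,dz_* .
$$
It satisfies $\int J(f,h)\,dv=0$. For a positive function $f(t,z)$ we define
$$
r:=\frac{Df-\e^{-1}J(f,f)}f,\qquad s:=\int fr\,dv,\qquad
\psi:=\beta_\ell\, w_-\Big(\frac{f(x,v')f(x_*,v'_*)}{f(x,v)f(x_*,v_*)}-1\Big).
$$
The kernel $\psi(t,z,z_*)$ is symmetric and vanishes when $x=x_*$. The next statement is proved in Section~\ref{sec:kin}.

\begin{prop}\label{kin}
There is a universal integer $k\ge3$ such that, with
$$
V:=\e^{-\delta/(4k)},\qquad \mathsf e(v):=\la v\ra^ke^{C\e|v|^2},
$$
one can find probability densities $f_t$, smooth in $(t,x)$ for each $v$, with the following properties.
\begin{enumerate}
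\item[(i)] $|f-\cM|\le\e^{1/2}\cM$, $\ |\int f\phi\,dv-W|\le e^{-\gamma V^2}$, and $\iint|f-\cM(1+\e g_1)|^2\cM^{-1}\le C\e^4$.
\item[(ii)] $|\psi|\le C\e a\,\beta_\ell\,\mathsf e(v)\mathsf e(v_*)$ everywhere, and $|r|\le C\e^2a\la v\ra^k$ for $|v|\le V$.
\item[(iii)] $|r|+|\nabla_{t,x}r|+|\partial_t\log f|\le\e^{-C}\mathsf e(v)$, and $\psi$ is Lipschitz in $(t,x,x_*)$ with constant $\e^{-C}\mathsf e(v)\mathsf e(v_*)$.
\end{enumerate}
\end{prop}

We fix this $f$. Note that $V^{2k}=\e^{-\delta/2}$, that $\e V^2\le1$, and that $e^{-\gamma V^2}$ is smaller than any power of $\e$. In particular $|s|\le C\e^2a$. For a configuration $Z$, set $\zeta:=\mu-f_t$ and
$$
G_t(Z):=f_t^{\otimes N}(Z)\exp\Big(-\frac N2\big\la\zeta\otimes\zeta,U_\ell(x-x_*)\big\ra\Big).
$$

\begin{lem}\label{identity}
The defect $\cD:=(\cK G-\Lambda G-\mathbf DG)/G$ is given by
$$
\cD=\frac N{2\e}\la\zeta\otimes\zeta,\psi\ra-N\la\zeta,r+U_\ell*s\ra .
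$$
\end{lem}
\begin{proof}
Put $\tilde\psi:=\psi-\beta_\ell w$. The exponential factor in $G$ is unchanged by collisions, and $w_+=w_-+w$. Hence
$$
\frac{\cK G-\Lambda G}G=\frac N{2\e}\la\mu\otimes\mu,\tilde\psi\ra,\qquad D\log f=\frac1\e\int\tilde\psi\,f(z_*)\,dz_*+r .
$$
Conservation of mass gives $\la f\otimes f,\tilde\psi\ra=0$ and $\la f,r\ra=0$. Therefore
\begin{equation}\label{id1}
\frac{\cK G-\Lambda G}G-\mathbf D\log f^{\otimes N}=\frac N{2\e}\la\zeta\otimes\zeta,\tilde\psi\ra-N\la\zeta,r\ra .
\end{equation}
Along free flight, $\partial_t\int\zeta\,dv+\Div\int v\zeta\,dv=-s$. Moreover $(v-v_*)\cdot\nabla U_\ell(x-x_*)=\e^{-1}\beta_\ell w$ by the definition of $U_\ell$. It follows that
$$
\frac N2\,\mathbf D\la\zeta\otimes\zeta,U_\ell\ra=\frac N{2\e}\la\zeta\otimes\zeta,\beta_\ell w\ra-N\la\zeta,U_\ell*s\ra .
$$
Adding this to \eqref{id1} proves the lemma.
\end{proof}

We now define the tube. Let $\one_V:=\one_{|v|\le V}$ and
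$$
\psi^V:=\frac{\psi\,\one_V\otimes\one_V}{\e a},\qquad r^V:=\frac{(r+U_\ell*s)\one_V}a,\qquad\phi^V:=\big(1,v\one_V,\tfrac12|v|^2\one_V\big).
$$
By Proposition~\ref{kin},
\begin{equation}\label{trunc}
|\psi^V|\le C\beta_\ell\la v\ra^k\la v_*\ra^k\,\one_V\otimes\one_V,\qquad|r^V|\le C\e^2\la v\ra^k\one_V .
\end{equation}
The size of a fluctuation is measured by $\cN_t(Z):=X_t+|Q_t|$, where
$$
X_t:=N\Big\|\int\phi^V\zeta\,dv\Big\|_\ell^2,\qquad Q_t:=\frac N2\la\zeta\otimes\zeta,\psi^V\ra-N\la\zeta,r^V\ra .
$$
Since $|\widehat{U_\ell}(\xi)|=d|\widehat U(\ell\xi)|\le C\la\ell\xi\ra^{-6}$, we have
\begin{equation}\label{Gf}
e^{-CX_t}f_t^{\otimes N}\le G_t\le e^{CX_t}f_t^{\otimes N}.
\end{equation}
For constants $A_0\ge1$ and $\lambda>0$, chosen below independently of $\e$, set
$$
A(t):=A_0R\exp\Big(\lambda\int_0^ta\Big),\qquad\Omega_t:=\Big\{Z:\ \cN_t(Z)<A(t),\ \max_i|v_i|\le V\Big\}.
$$
Let $\tau$ be the first time at which $Z(t)\notin\Omega_t$, with $\tau=\infty$ if there is none in $[0,T]$. By \eqref{H2}, for small $\e$,
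\begin{equation}\label{Arange}
R\le A(t)\le\e^{-\delta/4}R .
\end{equation}
On $\Omega_t$, the quantities $\cD$ and $aQ_t$ differ only by integrals against $f\one_{|v|>V}$. By Proposition~\ref{kin}, these are at most $N\e^{-C}e^{-\gamma V^2}\le a$. Hence
\begin{equation}\label{defect}
\cD\le2a(t)A(t)\qquad\text{on }\Omega_t .
\end{equation}

\begin{lem}\label{compare}
Assume that $f_{\rm in}^{\otimes N}\le e^{B_0}G_0$ on a Borel set $E_0$, and let $B(t):=B_0+2\int_0^taA$. For every $t\le T$ and every Borel set $E$,
$$
\P\big(Z(0)\in E_0,\ t<\tau,\ Z(t)\in E\big)\le e^{B(t)}\int_{E\cap\Omega_t}G_t\,dZ .
$$
\end{lem}
\begin{proof}
Let $H_t:=e^{B(t)}G_t$. By \eqref{defect}, $(\mathbf D+\Lambda)H\ge\cK H$ on $\Omega_t$. Let $F^j_t$ be the density of $Z(t)$ on the event that $Z(0)\in E_0$, that $t<\tau$, and that at most $j$ collisions have occurred. It vanishes outside $\Omega_t$. We prove $F^j\le H$ by induction, starting from $F^{-1}:=0$.

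Fix $Z\in\Omega_t$, and let $Z_{t'}$ be the free flight passing through $Z$ at time $t$. Let $t_0$ be the infimum of the times $t'\ge0$ such that this flight stays in the tube during $[t',t]$. Consider a trajectory reaching $Z$ at time $t<\tau$. Either it has had no collision, which forces $t_0=0$, or its last collision took place in $[t_0,t]$. With $\Lambda$ integrated along the flight, this gives almost everywhere
$$
F^j_t(Z)\le\one_{t_0=0}\,e^{-\int_0^t\Lambda}H_0(Z_0)+\int_{t_0}^te^{-\int_{t'}^t\Lambda}\,\cK F^{j-1}_{t'}(Z_{t'})\,dt' .
$$
On this part of the flight, $\cK F^{j-1}\le\cK H\le(\mathbf D+\Lambda)H$. The right-hand side is thus at most $H_t(Z)$. We conclude by letting $j\to\infty$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}
The following three propositions are proved in Section~\ref{sec:prob}. The constants in the first two do not depend on $A_0$ or $\lambda$.

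\begin{prop}\label{shell}
There are $C_1,\gamma_1>0$ such that, for $t\le T$ and every number $A\in[C_1R,\e^{-\delta/4}R]$,
$$
\int_{\{A/4\le\cN_t<A\}}G_t\,dZ\le e^{-\gamma_1A}.
$$
\end{prop}

\begin{prop}\label{initial}
There are $C_2>0$ and a permutation invariant set $E_0$ such that $\P(Z(0)\notin E_0)\le Ce^{-R}$ and, on $E_0$,
$$
\cN_0\le C_2R,\qquad f_{\rm in}^{\otimes N}\le e^{C_2R}G_0 .
$$
\end{prop}

\begin{prop}\label{inside}
Assume \eqref{Arange}, and let $Z\in\Omega_t$.
\begin{enumerate}
\item[(i)] One collision changes $\cN_t$ by at most $A(t)/4$. The rate $\Lambda$ and the Lipschitz constant of $\cN$ along free flight are at most $\e^{-C}$.
\item[(ii)] Let $\mathcal L$ be the generator of the process. For every integer $q\ge2$, the function $Y_q:=\sum_i|v_i|^{2q}$ satisfies $\mathcal LY_q(Z)\le C_qN/\e$.
\end{enumerate}
\end{prop}

Choose
$$
\lambda:=8/\gamma_1,\qquad A_0:=\max\big(1,\ C_1,\ 4C_2,\ 4C_2/\gamma_1,\ 2/\gamma_1\big),
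$$
and apply Lemma~\ref{compare} with $B_0=C_2R$. Since $A'=\lambda aA$,
$$
B(t)\le C_2R+\frac2\lambda A(t)\le\frac{\gamma_1}2A(t).
$$
The factor $1/\lambda$ here is what replaces any smallness of the flow. Proposition~\ref{shell} now gives, for $t\le T$,
\begin{equation}\label{rare}
\P\big(Z(0)\in E_0,\ t<\tau,\ \cN_t\ge A(t)/4\big)\le e^{-\gamma_1A(t)/2}\le e^{-R}.
\end{equation}

If $\tau\le T$, right continuity shows that $\cN_\tau\ge A(\tau)$ or that some speed exceeds $V$ at time $\tau$. For the first case, let $\Theta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Put $\Phi_t:=\Theta(\cN_t/A(t))$, so that $\Phi_0=0$ on $E_0$. Before $\tau$, Proposition~\ref{inside}(i) shows that $(\partial_t+\mathcal L)\Phi$ vanishes where $\cN_t<A(t)/4$, and is at most $\e^{-C}$ elsewhere. Dynkin's formula and \eqref{rare} yield
$$
\P\big(Z(0)\in E_0,\ \tau\le T,\ \cN_\tau\ge A(\tau)\big)\le\E\big[\one_{E_0}(Z(0))\,\Phi_{\tau\wedge T}\big]\le\e^{-C}Te^{-R}.
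$$
For the second case, \eqref{data} and the Cauchy-Schwarz inequality give $\E Y_q(Z(0))\le C_qN$. By Dynkin's formula and Proposition~\ref{inside}(ii),
$$
\P\Big(\tau\le T,\ \max_i|v_i(\tau)|>V\Big)\le V^{-2q}\,\E Y_q(Z(\tau\wedge T))\le C_qN(1+T/\e)V^{-2q}.
$$
This is $O(\e^{m+1})$ for a large fixed $q$. In view of \eqref{R}, the event $\mathcal S:=\{Z(0)\in E_0,\ \tau>T\}$ has probability at least $1-\e^m$.

On $\mathcal S$ we have $X_t\le A_0e^{\lambda K}R$ and $\int\phi^V\mu\,dv=W^N$ for all $t\le T$. Also $\int\phi^Vf\,dv=W+O(e^{-\gamma V^2})$. This proves \eqref{conv}.

Finally, the law of $Z(t)$ conditioned on $\mathcal S$ is symmetric. By Lemma~\ref{compare} and \eqref{Gf} it is bounded by $e^{CR}f_t^{\otimes N}$, so its entropy relative to $f_t^{\otimes N}$ is at most $CR$. By superadditivity, its first marginal has entropy at most $CR/N$ relative to $f_t$. Pinsker's inequality, Proposition~\ref{kin}(i) and $\P(\mathcal S^c)\le\e^2$ give the last assertion. \qed

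\subsection{Proof of Theorem~\ref{limits}}
After decreasing $\delta$ and increasing $m$, \eqref{regime} holds for small $\e$. It remains to exhibit regular flows.

\smallskip\noindent$\bullet$ {\it The compressible case.} In the variables $(\rho,u,\theta)$ the Euler system is symmetrized by the positive matrix ${\rm diag}(\partial_\rho p/\rho,\ \rho I,\ 3\rho/(2\theta))$. So $W^1$ exists and is smooth on $[0,T]$, and it is mean free. By Taylor's formula, $W^0+\e W^1$ solves \eqref{NSF} up to $O(\e^2)$. It is therefore a regular flow with $a$ constant, and Theorem~\ref{main} applies.

\smallskip\noindent$\bullet$ {\it The incompressible case.} Put $h:=(1+b)/(1+2b)$, so that $\bar\rho=-h\bar\theta$. Define
$$
(\rho,u,\theta)(t,x):=\big(1+\e\bar\rho+\e^2\rho_2,\ \e\bar u+\e^2u_2,\ 1+\e\bar\theta\big)(\e t,x).
$$
Here $u_2:=h\kappa c_p^{-1}\nabla\bar\theta$, and $\rho_2$ is the mean free function such that
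$$
(1+2b)(\rho_2+\bar\rho\bar\theta)+b\bar\rho^2-\bar p\quad\text{does not depend on }x .
$$
Then $p=1+b+O(\e^2)$ and $\nabla p=\e^2\nabla\bar p+O(\e^3)$. The terms of order $\e$ in \eqref{NSF} vanish. With $\bar D:=\partial_t+\bar u\cdot\nabla$, those of order $\e^2$ are
$$
\bar D\bar\rho+\Div u_2,\qquad\bar D\bar u+\nabla\bar p-\eta\Delta\bar u,\qquad\tfrac32\bar D(\bar\rho+\bar\theta)+\big(\tfrac52+b\big)\Div u_2-\kappa\Delta\bar\theta .
$$
They vanish too, because $\Div u_2=h\bar D\bar\theta$ and $c_p=\frac32+(1+b)h$.

Every Sobolev norm of $(\bar u,\bar\theta)(t)$ is $O((1+t)^{-2})$. This is clear on a compact interval. It also holds for a global smooth solution, since mean free solutions on the torus decay exponentially. The remaining terms in \eqref{NSF} are thus $O(\e^3(1+\e t)^{-2})$. Our flow is therefore regular on $[0,T/\e]$, with $a(t)=C\e(1+\e t)^{-2}$. As $g_1=O(\e\la v\ra^C)$, condition \eqref{data} holds. We divide \eqref{conv} by $\e$ to conclude. \qed

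\section{Estimates on the kinetic approximation}\label{sec:kin}
This section proves Proposition~\ref{kin}. Let $\mathcal P$ be the space of smooth functions of $c$ all of whose derivatives have polynomial growth. We call \emph{admissible} a finite sum of products of three factors: a smooth function of $(\rho,u,\theta,d)$, a nonconstant monomial in the derivatives of $(\rho,u,\theta)$, and an element of $\mathcal P$. If only derivatives of order at most five occur, an admissible function is $O(a\la v\ra^j)$ for some universal $j$.

The class is stable under $\nabla_{t,x}$ at fixed $v$, under multiplication by $v$, and under $\Pi$. It is stable under $L^{-1}(I-\Pi)$ by Lemma~\ref{inverse}. Collision integrals against $M(c_*)$ also preserve $\mathcal P$, as one sees by integrating in the variable $c-c_*$.

We write $\mathcal O(\e^2)$ for a function bounded by $C\e^2a\la v\ra^je^{C\e|v|^2}$ with $j$ universal. We put $\partial_\om:=\om\cdot\nabla_x$, $\sigma:=c\cdot\om$ and $\sigma_*:=c_*\cdot\om$, and we use
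\begin{equation}\label{sphere}
\int\om_i\om_j\,d\om=\frac{4\pi}3\delta_{ij},\qquad\int\om_i\om_j\om_k\om_l\,d\om=\frac{4\pi}{15}(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).
\end{equation}

\subsection{Expansion of the collision operator}
Set $x_*=x+\ell y$ in $J$ and expand in $\ell$. This gives $J=J_0+\e J_1+\e^2J_2+\cdots$, where
$$
J_j(f,h):=\frac{d_j}{j!}\iint\big[w_-f(v')\,\partial_\om^jh(v_*')-w_+f(v)\,\partial_\om^jh(v_*)\big]\,d\om\,dv_*
$$
and all functions are evaluated at $x$. The Taylor remainders are controlled by
\begin{equation}\label{ratio}
\cM(x,v')\cM(x,v_*')=\cM(x,v)\cM(x,v_*),\qquad\Big|\log\frac{\cM(x_*,v)}{\cM(x,v)}\Big|\le C\e a\la v\ra^2,
\end{equation}
the second bound holding for $|x_*-x|\le\ell$. Changing $\om$ to $-\om$ in the gain term shows that $J_0$ is the Boltzmann operator. Thus $J_0(\cM,\cM)=0$ and
\begin{equation}\label{lin}
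J_0(\cM,\cM g)+J_0(\cM g,\cM)=\rho\sqrt\theta\,\cM\,Lg .
\end{equation}

\begin{lem}\label{micro}
Let $F:=\cM(1+\e g_1)$. Then
$$
\cM^{-1}\big(DF-\e^{-1}J(F,F)\big)=S_0+\e S_1+\mathcal O(\e^2),
$$
where $S_0\in\Ker L$, and $S_1$ is admissible with derivatives of order at most two.
\end{lem}
\begin{proof}
Taylor's formula and \eqref{ratio} give the expansion, with
\begin{align*}
\cM S_0&=D\cM-J_1(\cM,\cM)-\rho\sqrt\theta\,\cM Lg_1,\\
\cM S_1&=D(\cM g_1)-J_2(\cM,\cM)-J_1(\cM,\cM g_1)-J_1(\cM g_1,\cM)-J_0(\cM g_1,\cM g_1).
\end{align*}
We compute $S_0$ modulo $\Ker L$. For any first order derivative $\partial$ in $(t,x)$,
\begin{equation}\label{dlog}
\partial\log\cM=\frac{\partial\rho}\rho+\frac{c\cdot\partial u}{\sqrt\theta}+(|c|^2-3)\frac{\partial\theta}{2\theta}.
\end{equation}
Hence $D\log\cM\equiv\sA:\nabla u+\sB\cdot\nabla\theta/\sqrt\theta$. Next, the symmetry $\om\to-\om$ gives
$$
\frac{J_1(\cM,\cM)}\cM=-\frac{d_1}2\iint\cM(v_*)\,w\,\big[\partial_\om\log\cM(v'_*)+\partial_\om\log\cM(v_*)\big]\,d\om\,dv_* .
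$$
Here $w=\sqrt\theta(\sigma-\sigma_*)$, and $c'_*$ is obtained from $c_*$ by replacing $\sigma_*$ with $\sigma$. The Gaussian integration in $c_*$ leaves
$$
-\frac{d_1}2\rho\sqrt\theta\int\Big[2\sigma\frac{\partial_\om\rho}\rho+(\sigma^2-1)\frac{\om\otimes\om:\nabla u}{\sqrt\theta}+(\sigma^3-\sigma)\frac{\partial_\om\theta}{2\theta}\Big]d\om .
$$
By \eqref{sphere}, this is $-b\rho\big(\frac25\sA:\nabla u+\frac35\sB\cdot\nabla\theta/\sqrt\theta\big)$ modulo $\Ker L$. Definition \eqref{g1} then gives $S_0\in\Ker L$.
\end{proof}

\subsection{The conservation laws}
\begin{lem}\label{macro}
There holds $\int\big(DF-\e^{-1}J(F,F)\big)\phi\,dv=O(\e^2a)$.
\end{lem}
\begin{proof}
Test $\int J(F,F)\phi\,dv$ against a function $\chi(x)$, and exchange the two particles. Since $\phi$ is a collision invariant, the result is
$$
\frac12\int\beta(y)F(x,v)F(x+\ell y,v_*)\,w_+\big(\phi(v)-\phi(v')\big)\big(\chi(x+\ell y)-\chi(x)\big)\,dx\,dy\,dv\,dv_* .
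$$
Hence $\int J(F,F)\phi\,dv=-\e\Div\mathbf K$, where
$$
\mathbf K:=\frac d2\int_0^1\!\!\int y\beta(y)\,F(x-\varsigma\ell y,v)F(x+(1-\varsigma)\ell y,v_*)\,w_+\big(\phi(v)-\phi(v')\big)\,dy\,dv\,dv_*\,d\varsigma .
$$
Here $\phi(v)-\phi(v')=w\,\big(0,\om,\frac12\om\cdot(v+v_*)\big)$. As $g_1\perp\Ker L$, the quantity to be estimated is $\partial_tW+\Div(\int v\phi F\,dv+\mathbf K)$.

The kinetic fluxes $\int v\phi F\,dv$ are $\rho u$, $\rho u\otimes u+P$ and $Eu+Pu+q$. The rotational invariance of $L$ gives $P=\rho\theta I+P^\circ$ and
$$
P^\circ=-\e\eta_0\sqrt\theta\,\big(1+\tfrac25b\rho\big)\mathbb Du,\qquad q=-\e\kappa_0\sqrt\theta\,\big(1+\tfrac35b\rho\big)\nabla\theta .
$$
For the collisional flux, Taylor's formula gives $\mathbf K=\mathbf K^0+\e\mathbf K^1$, up to a term whose divergence is $O(\e^2a)$. With integration over $(\om,v,v_*)$,
\begin{align*}
\mathbf K^0&=\frac{d_1}2\int\om\,FF_*\,w_+(\phi-\phi'),\\
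\mathbf K^1&=\frac{d_2}4\int\om\,\cM\cM_*\big(\partial_\om\log\cM_*-\partial_\om\log\cM\big)\,w_+(\phi-\phi').
\end{align*}
In $\mathbf K^0$, the exchange of $v$ and $v_*$ replaces $w_+^2$ by $w^2/2$. By \eqref{sphere}, its momentum and energy components are
$$
P^0:=\frac{b\rho}5\big(2P+(\operatorname{tr}P)I\big)=b\rho^2\theta I+\tfrac25b\rho P^\circ\qquad\text{and}\qquad P^0u+\tfrac35b\rho\,q .
$$
In $\mathbf K^1$ we first integrate the components of $c$ and $c_*$ orthogonal to $\om$. By \eqref{dlog}, the difference of logarithmic derivatives becomes
$$
-(\sigma-\sigma_*)\Big[\frac{\om\otimes\om:\nabla u}{\sqrt\theta}+(\sigma+\sigma_*)\frac{\partial_\om\theta}{2\theta}\Big].
$$
The variables $\sigma\pm\sigma_*$ are independent centered Gaussians of variance $2$, and $(\sigma-\sigma_*)_+^3$ has mean $4/\sqrt\pi$. So the momentum and energy components of $\mathbf K^1$ are
$$
P^1:=-\varpi\big(\tfrac35\mathbb Du+(\Div u)I\big)\qquad\text{and}\qquad P^1u-\tfrac32\varpi\nabla\theta .
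$$
These contributions add up to the fluxes of \eqref{NSF}--\eqref{coef}. The lemma follows from the definition of a regular flow.
\end{proof}

\subsection{Proof of Proposition~\ref{kin}}
By Lemmas~\ref{micro} and~\ref{macro}, the five moments of $S_0+\e\Pi S_1$ are $O(\e^2a)$. This function lies in $\Ker L$, so it is $\mathcal O(\e^2)$. Set
$$
g_2:=(\rho\sqrt\theta)^{-1}L^{-1}(I-\Pi)S_1,\qquad g:=\e g_1+\e^2g_2,\qquad F^\sharp:=\cM(1+g).
$$
By \eqref{lin}, adding $\e^2\cM g_2$ to $F$ changes the expression in Lemma~\ref{micro} by $-\e(I-\Pi)S_1+\mathcal O(\e^2)$. Therefore
\begin{equation}\label{res}
\cM^{-1}\big(DF^\sharp-\e^{-1}J(F^\sharp,F^\sharp)\big)=\mathcal O(\e^2).
\end{equation}
Only finitely many powers of $\la v\ra$ occur in this section, and none depends on $V$. We take $k$ larger than all of them, and define
$$
f:=\mathfrak z(t)^{-1}\cM\big(1+g\one_{|v|\le2V}\big),
$$
where $\mathfrak z$ normalizes the mass. Since $\int\rho=1$ and $g\perp\Ker L$, the function $\mathfrak z-1$ and its first two derivatives are $O(e^{-\gamma V^2})$. Moreover $|g|\le C\e V^k=o(\e^{1/2})$ for $|v|\le2V$. Property (i) follows.

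The quotient in the definition of $\psi$ is a product of two factors. The one coming from $\cM$ has logarithm $O(\e a(\la v\ra^2+\la v_*\ra^2))$ by \eqref{ratio}. The one coming from $g$ is bounded, and it differs from $1$ by $O(\e a\la v\ra^{k-1}\la v_*\ra^{k-1})$. This gives the bound on $\psi$ in (ii).

Now let $|v|\le V$. If $|v_*|\le V$ as well, the four velocities in $J$ are below $2V$, so the truncation is not seen. By \eqref{ratio}, the region $|v_*|>V$ contributes $O(e^{-\gamma V^2})\cM$ to both $J(f,f)$ and $J(F^\sharp,F^\sharp)$. The bound on $r$ in (ii) thus follows from \eqref{res} and $a\ge\e^m$.

Property (iii) is obtained by differentiating the formulas for $f$, $r$ and $\psi$, which costs at most a fixed power of $\e^{-1}$. Only one point needs care: in $\psi$, the velocities $v',v'_*$ depend on the positions through $\om$. To make $\psi$ Lipschitz, we take the cutoff $\one_{|v|\le2V}$ in the definition of $f$ to mean a smooth function of $v/V$ with values in $[0,1]$, equal to $1$ for $|v|\le\frac32V$ and to $0$ for $|v|\ge2V$. The preceding estimates are unaffected, since $|v|,|v_*|\le V$ implies $|v'|,|v_*'|\le\sqrt2V$. Then $f$ is smooth in $v$, because $g$ is admissible. Finally $w_-$ is Lipschitz, and $|\nabla\om|\le C/\ell$ on the support of $\beta_\ell$. \qed

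\section{Proof of Propositions~\ref{shell}, \ref{initial} and~\ref{inside}}\label{sec:prob}
\subsection{Proof of Proposition~\ref{shell}}
Fix $t$, and let $\P_f,\E_f$ refer to the product law $f_t^{\otimes N}$. Set $y_*:=nV^{-2k}$. By \eqref{R}, $y_*\ge\frac12\e^{-\delta/2}R$. We use the two inequalities recalled in Appendix~\ref{app:conc}.

\smallskip\noindent{\it Step 1: Hilbert norms.} Let $0\le p_\xi\le C\la\ell\xi\ra^{-6}$, and let $\varphi$ be a component of $\phi^V$. Put
$$
Y:=N\sum_\xi p_\xi\big|\la\zeta,e^{-2\pi i\xi\cdot x}\varphi\ra\big|^2,\qquad\sigma^2:=\Big(\sup_\xi p_\xi\Big)\sup_x\int\varphi^2f\,dv\le C .
$$
Then $S:=\sqrt{NY}$ is the supremum of $\sum_ih(z_i)$ over the centered versions $h$ of the functions
$$
\varphi(v)\operatorname{Re}\sum_\xi\alpha_\xi\sqrt{p_\xi}\,e^{-2\pi i\xi\cdot x},\qquad\sum_\xi|\alpha_\xi|^2\le1 .
$$
A countable family of such $h$ suffices. By Parseval's identity their variances are at most $\sigma^2$. Since $\sum p_\xi\le C\ell^{-3}$, they are bounded by $\bar h:=CV^2\ell^{-3/2}$, and $\E_fS\le(\E_fS^2)^{1/2}\le CN^{1/2}\ell^{-3/2}$. For $0\le y\le y_*$, \eqref{regime} and $k\ge3$ give
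$$
\frac{\bar h\,\E_fS}N\le CV^2\e^{\delta/2}=o(1),\qquad\frac{\bar hy}{\sqrt N}\le CV^{2-k}\sqrt y=o(1)\sqrt y .
$$
Inequality \eqref{bousquet} therefore reads
\begin{equation}\label{hilbert}
\P_f\Big(\sqrt Y>C\ell^{-3/2}+(\sigma+o(1))\sqrt{2y}\Big)\le e^{-y},\qquad0\le y\le y_* .
\end{equation}
In particular $\P_f(X_t>Cy)\le5e^{-y}$ for $R\le y\le y_*$.

\smallskip\noindent{\it Step 2: the term $Q_t$.} Let $R\le y\le y_*$. By \eqref{trunc} and Bernstein's inequality, outside a set of probability $2e^{-y}$,
$$
N|\la\zeta,r^V\ra|\le C\big(\sqrt{N\e^4y}+\e^2V^ky\big)\le Cy .
$$
Let $\psi_1(z):=\int\psi^V(z,z_*)f(z_*)\,dz_*$ and
$$
h(z,z_*):=\psi^V(z,z_*)-\psi_1(z)-\psi_1(z_*)+\la f,\psi_1\ra .
$$
This kernel is symmetric and centered in each variable, and
$$
N\la\zeta\otimes\zeta,\psi^V\ra=\frac1N\sum_{i,j}h(z_i,z_j).
$$
Since $\psi^V(z,z)=0$ and $|\psi_1|\le CV^k$, the diagonal contributes at most $CV^k\le y$. The velocity moments of $f$ are bounded uniformly in $x$, so \eqref{trunc} gives
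$$
\|h\|_2\le C\ell^{-3/2},\quad\|h\|_{\rm op}\le C,\quad\|h\|_{\infty,2}\le CV^k\ell^{-3/2},\quad\|h\|_\infty\le CV^{2k}\ell^{-3}.
$$
The operator bound uses the Cauchy-Schwarz inequality in velocity and Young's inequality in $x$, with $\|\beta_\ell\|_{L^1}=4\pi$. By \eqref{ustat}, outside a set of probability $Ce^{-y}$,
$$
\frac1N\Big|\sum_{i\ne j}h(z_i,z_j)\Big|\le C\Big(\sqrt{\ell^{-3}y}+y+\frac{V^ky^{3/2}}{\sqrt n}+\frac{V^{2k}y^2}n\Big)\le Cy .
$$
Together with Step 1, this provides a constant $C_0$ such that
\begin{equation}\label{tail}
\P_f(\cN_t\ge C_0y)\le Ce^{-y},\qquad R\le y\le y_* .
\end{equation}

\smallskip\noindent{\it Step 3: the Gibbs factor.} Let $Y$ be the quantity of Step 1 with $\varphi=1$ and $p_\xi=(\widehat{U_\ell}(\xi))_-$. Then $G_t\le e^{Y/2}f_t^{\otimes N}$ and $Y\le CX_t$. The last condition in \eqref{H1} gives $\sigma^2\le1-K^{-1}+o(1)$. With $\vartheta:=1-(2K)^{-1}$, estimate \eqref{hilbert} implies
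$$
\P_f\big(Y/2>C\ell^{-3}+\vartheta y\big)\le e^{-y},\qquad0\le y\le y_* .
$$
On $\{\cN_t<A\}$ we have $Y\le C\e^{-\delta/4}R\le y_*$, so only this range of $y$ matters. Fix $p>1$ with $p\vartheta<1$. Integrating the tail bound gives $\E_f[e^{pY/2}\one_{\cN_t<A}]\le e^{CR}$. Now use H\"older's inequality and \eqref{tail} with $y=A/(4C_0)$. For $A\ge4C_0R$,
$$
\int_{\{A/4\le\cN_t<A\}}G_t\,dZ\le\exp\Big(CR-\Big(1-\frac1p\Big)\frac A{4C_0}\Big).
$$
This proves the proposition, with $\gamma_1:=(1-1/p)/(8C_0)$ and $C_1$ large enough. \qed

\subsection{Proof of Proposition~\ref{initial}}
By \eqref{data} and Proposition~\ref{kin}(i),
$$
\int\frac{f_{\rm in}^2}{f_0}=1+\int\frac{(f_{\rm in}-f_0)^2}{f_0}\le1+C_3\e^4 .
$$
So $\Gamma:=f_{\rm in}^{\otimes N}/f_0^{\otimes N}$ satisfies $\E\Gamma=\E_f\Gamma^2\le e^{C_3R}$. By Markov's inequality, $\P(\Gamma>e^{(C_3+1)R})\le e^{-R}$. By the Cauchy-Schwarz inequality and \eqref{tail},
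$$
\P\big(\cN_0\ge C_0(C_3+2)R\big)\le e^{C_3R/2}\big(Ce^{-(C_3+2)R}\big)^{1/2}\le Ce^{-R}.
$$
Let $E_0$ be the set where neither event occurs. The conclusion follows from \eqref{Gf}. \qed

\subsection{Proof of Proposition~\ref{inside}}
Let $\chi$ be smooth and supported in the unit ball, and put $\chi_x:=\ell^{-3}\chi((\cdot-x)/\ell)$. Then $\sum_\xi\la\ell\xi\ra^6|\widehat{\chi_x}(\xi)|^2\le C\ell^{-3}\|\chi\|_{H^3}^2$. On $\Omega_t$ we have $X_t/n=o(1)$, by \eqref{R} and \eqref{Arange}. Hence, uniformly in $x$,
\begin{equation}\label{local}
\Big|\la\mu,\chi_x\phi\ra-\int\chi_xW\Big|\le C\|\chi\|_{H^3}\big((X_t/n)^{1/2}+e^{-\gamma V^2}\big)=o(1)\|\chi\|_{H^3}.
\end{equation}
Taking $\chi=\beta$ gives
\begin{equation}\label{upper}
\sup_x\frac1N\sum_j\beta_\ell(x_j-x)\la v_j\ra^2\le C .
\end{equation}

\smallskip\noindent{\it Proof of} (i). A collision modifies two velocities and no position. It changes $\sqrt{X_t}$ by at most $CV^2n^{-1/2}\le1$. By \eqref{trunc} and \eqref{upper}, it changes $Q_t$ by at most $CV^{2k}$. The change in $\cN_t$ is thus at most $2\sqrt{A(t)}+1+C\e^{-\delta/2}$, which is below $A(t)/4$ because $A(t)\ge\gamma\e^{-3}$. The bounds by $\e^{-C}$ follow from Proposition~\ref{kin}(iii), together with $|v_i|\le V$, $N\le\e^{-m}$, $a\ge\e^m$, $|a'|\le K$ and $\sum_\xi|\xi|\la\ell\xi\ra^{-6}\le C\ell^{-4}$.

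\smallskip\noindent{\it Proof of} (ii). In this part, constants may depend on $q$. For a collision with $|v_*|\le|v|$, put
$$
\Delta:=|v'|^{2q}+|v'_*|^{2q}-|v|^{2q}-|v_*|^{2q}.
$$
Conservation of energy gives $\Delta\le(|v|^2+|v_*|^2)^q-|v|^{2q}$. Since $w_+\le2|v|$,
\begin{equation}\label{gain}
w_+\Delta\le C|v|^{2q-1}|v_*|^2 .
\end{equation}

We next show that a fast particle always has slow partners at an oblique angle. Fix a nonzero smooth function $0\le\chi\le\beta$ supported where $y_1/|y|\in[\frac13,\frac23]$. Apply \eqref{local} to all its rotations, which have uniformly bounded $H^3$ norms. The local mass they detect is at least $\gamma$, and the local energy is at most $C$. By Chebyshev's inequality there is a constant $V_1$ such that, whenever $v_i\ne0$,
\begin{equation}\label{lower}
\frac1N\sum_{j\in I_i}\beta_\ell(x_j-x_i)\ge\gamma,\qquad I_i:=\Big\{j:\ |v_j|\le V_1,\ \frac{x_j-x_i}{|x_j-x_i|}\cdot\frac{v_i}{|v_i|}\in\big[\tfrac13,\tfrac23\big]\Big\}.
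\end{equation}
Take $v=v_i$ and $v_*=v_j$ with $j\in I_i$, and let $\varsigma:=\om\cdot v/|v|$. The collision exchanges the components along $\om$, so
$$
|v'|^2=(1-\varsigma^2)|v|^2+O(1),\qquad|v_*'|^2=\varsigma^2|v|^2+O(1).
$$
Now $(1-\varsigma^2)^q+\varsigma^{2q}\le1-\frac{16}{81}$ and $w\ge\frac13|v|-V_1$. Hence there is a constant $V_2>V_1$ such that
\begin{equation}\label{loss}
w_+\Delta\le-\gamma|v|^{2q+1}\qquad\text{if }|v|\ge V_2 .
\end{equation}

In $\mathcal LY_q=(N\e)^{-1}\sum_{i<j}\beta_\ell w_+\Delta$, assign each pair to its faster particle. Use \eqref{lower} and \eqref{loss} for the pairs just described, and \eqref{upper} and \eqref{gain} for all others. We obtain
$$
\mathcal LY_q\le\frac1\e\sum_i\big(C|v_i|^{2q-1}-\gamma|v_i|^{2q+1}\one_{|v_i|\ge V_2}\big)\le\frac{C_qN}\e .
$$
This ends the proof of Proposition~\ref{inside}. \qed

\appendix
\section{Results on the linearized collision operator}
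We use the following classical facts (see~\cite[Chapter 7]{CIP}). One has $L=-\nu+\mathsf K$, where $\nu(c)$ is comparable to $\la c\ra$, and $\mathsf K$ is bounded on $L^2(M)$ and from $L^2(M)$ to $L^\infty_{\rm loc}$. The operator $L$ is self-adjoint and nonpositive, and it has a bounded inverse on $(\Ker L)^\perp$. Polynomial bounds on this inverse are also well known. We prove the version needed above.

\begin{lem}\label{inverse}
The operator $L^{-1}(I-\Pi)$ maps $\mathcal P$ to itself.
\end{lem}
\begin{proof}
Suppose that $g\in L^2(M)$ solves $Lg=S$, with $|S|\le\la c\ra^j$ and $j\ge3$. By dominated convergence, as $|c|\to\infty$,
$$
\frac1{\nu\la c\ra^j}\iint M_*\big((c-c_*)\cdot\om\big)_+\big(\la c'\ra^j+\la c'_*\ra^j+\la c_*\ra^j\big)\longrightarrow2\int_0^1t\big((1-t^2)^{j/2}+t^j\big)dt=\frac4{j+2}.
$$
So for $c_0$ large, $\mathsf K_1:=\one_{|c|>c_0}\nu^{-1}\mathsf K$ is a strict contraction on $\la c\ra^jL^\infty$. It is also one on $L^2(M)$, because $\nu\to\infty$. We have
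$$
g=\mathsf K_1g+\nu^{-1}\big(\one_{|c|\le c_0}\mathsf Kg-S\big),
$$
and the Neumann series for this equation converges in both spaces. Hence
\begin{equation}\label{poly}
|g|\le C_j\big(1+\|\Pi g\|_{L^2(M)}\big)\la c\ra^j .
\end{equation}

Now let $S\in\mathcal P$. Write $L_F$ for the operator $L$ with $M$ replaced by $F$, and $\delta_hg:=(g(\cdot+h)-g)/|h|$ for $0<|h|\le1$. Galilean invariance gives
$$
L\delta_hg=\delta_hS-L_{\delta_hM}\big(g(\cdot+h)\big).
$$
The right-hand side has polynomial growth uniformly in $h$. Also $\Pi\delta_hg$ is bounded, as one sees by moving the difference onto the Gaussian. By \eqref{poly}, $g$ is locally Lipschitz and $\nabla g$ has polynomial growth. Moreover $L\partial g=\partial S-L_{\partial M}g$. Since $\partial(L_Fg)=L_F\partial g+L_{\partial F}g$, the argument applies by induction to all derivatives.
\end{proof}

\section{Results on concentration}\label{app:conc}
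Let $z_1,\dots,z_N$ be independent with law $f$.

\smallskip\noindent$\bullet$ {\it Suprema of sums} (Bousquet~\cite{Bou}). Let $\mathcal H$ be a countable family of centered functions with $|h|\le\bar h$ and $\int h^2f\le\sigma^2$. Then $S:=\sup_{\mathcal H}\sum_ih(z_i)$ satisfies, for $y\ge0$,
\begin{equation}\label{bousquet}
\P\Big(S>\E S+\sqrt{2y\,(N\sigma^2+2\bar h\,\E S)}+\bar hy/3\Big)\le e^{-y}.
\end{equation}
When $\mathcal H$ has a single element, this is Bernstein's inequality.

\smallskip\noindent$\bullet$ {\it Degenerate $U$-statistics} (Gin\'e, Lata\l a and Zinn~\cite{GLZ}; Houdr\'e and Reynaud-Bouret~\cite{HR}). Let $h(z,z_*)$ be bounded, symmetric and centered in each variable. Let $\|h\|_2$ be its norm in $L^2(f\otimes f)$ and $\|h\|_{\rm op}$ its norm as an integral operator on $L^2(f)$. Put $\|h\|_{\infty,2}:=\sup_z\|h(z,\cdot)\|_{L^2(f)}$. There is a universal $C$ such that for $y\ge1$, with probability at least $1-Ce^{-y}$,
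\begin{equation}\label{ustat}
\Big|\sum_{i\ne j}h(z_i,z_j)\Big|\le C\big(N\|h\|_2\,y^{1/2}+N\|h\|_{\rm op}\,y+N^{1/2}\|h\|_{\infty,2}\,y^{3/2}+\|h\|_\infty\,y^2\big).
\end{equation}

\end{document}
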